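\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb F}

\title{Cycle double covers of graphs with finitely many ends\\ of large edge-degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a connected, locally finite, bridgeless graph has a family of finite cycles covering each edge exactly twice, provided that only finitely many of its ends have edge-degree at least four. This covers all such graphs with finitely many ends, and removes the planarity hypothesis from a theorem of Javaheri.

We deduce the same conclusion for bridgeless graphs of any cardinality in which finite edge sets separate only boundedly many infinite components. We also deduce that every connected bridgeless cubic graph with finitely many ends embeds in a surface with all faces bounded by finite cycles.
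\end{abstract}

\section{Introduction}

A \emph{cycle double cover} of a graph is a family of finite cycles that contains every edge exactly twice. Szekeres \cite{Sz} and Seymour \cite{Se79} conjectured that all finite bridgeless graphs have one, and this was proved by OpenAI in 2026 \cite{OAI}; see also \cite{Ge,Oum}.

For infinite graphs, compactness does not settle the question, because finite cycles can converge to double rays. Bruhn, Diestel and Stein \cite{BDS} showed that the difference is real for Seymour's more general faithful cover conjecture: it passes from finite to locally finite graphs if infinite circuits are admitted, but not otherwise. Thomassen \cite{Th17} covered every bridgeless graph by finite cycles so that each edge is used between one and seven times. Javaheri \cite{Ja} recently obtained exact double covers for connected, locally finite, bridgeless graphs that have finitely many ends and a $2$-basis. These graphs are planar, and his proof uses the Four Colour Theorem.

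Here we dispense with planarity. We control the ends by the boundary-linked regions of Thomassen \cite{Th16} and the tree-cut decompositions of Pitz and Real \cite{PR}.

\subsection{The main result}

Graphs may have loops and parallel edges, and cycles are always finite. The \emph{edge-degree} of an end is the supremum of the sizes of families of edge-disjoint rays in it.

\begin{theorem}\label{main}
Let $G$ be a connected, locally finite, bridgeless graph. If only finitely many ends of $G$ have edge-degree at least $4$, then $G$ has a cycle double cover.
\end{theorem}

The finitely many exceptional ends may have infinite degree, and the other ends may be uncountable in number and accumulate at them. We do not settle the problem for all bridgeless graphs; Remark~\ref{limit} explains where the method stops.

\subsection{Graphs of arbitrary cardinality}

\begin{corollary}\label{general}
Let $G$ be a connected bridgeless graph and $n\in\mathbb N$. Suppose that for every finite $F\subseteq E(G)$, at most $n$ components of $G-F$ have infinitely many edges. Then $G$ has a cycle double cover.
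\end{corollary}

\begin{proof}
By a theorem of Laviolette \cite{La}, $G$ is an edge-disjoint union of countable connected subgraphs whose finite bonds are bonds of $G$. These subgraphs inherit both hypotheses. So we may assume that $G$ is countable, and also that it is loopless.

Replace each vertex of infinite degree by a one-way infinite ladder, and attach its edges bijectively to the vertices of the ladder. The resulting graph $G'$ is locally finite and bridgeless. Let $F'\subseteq E(G')$ be finite. Let $F$ consist of the edges of $G$ in $F'$, together with those attached to a finite component of $L-F'$ for some ladder $L$. Then $F$ is finite, and the edges of any component of $G-F$ lie in a single component of $G'-F'$. Every infinite component of $G'-F'$ contains infinitely many edges of $G$, so there are at most $n$ such components. Thus $G'$ has at most $n$ ends, and Theorem~\ref{main} applies. Contracting the ladders turns each cycle of the cover into a finite even subgraph of $G$, which splits into cycles.
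\end{proof}

\subsection{Embeddings with finite faces}

\begin{corollary}
Every connected bridgeless cubic graph with finitely many ends embeds, without accumulation points, in a surface without boundary so that every face is a disc bounded by a cycle.
\end{corollary}

\begin{proof}
Attach a disc along each cycle of a cycle double cover. Each edge lies in two discs, and each pair of edges at a vertex lies in exactly one. So the resulting locally finite complex is a surface.
\end{proof}

\subsection{How this paper is organised}

Section~\ref{prelim} states the results that we import. Sections~\ref{matching} and~\ref{models} concern finite graphs. They show that a finite piece of a cubic graph can be covered in many ways along its boundary (Theorem~\ref{model}). In particular, a cycle of the cover can be prescribed (Corollary~\ref{strong}). This is the subcubic case of the strong cycle double cover conjecture of Seymour and Goddyn, see \cite{Zh}, which Ulyanov \cite{Ul} proved for dominating cycles. We need the more flexible Theorem~\ref{model} as well, so we prove both. The reductions we use are modelled on Seymour's contraction of cycles in his $6$-flow theorem \cite{Se81}, on the recolouring in Vizing's adjacency lemma \cite{Vi}, and on Tutte's method of maximising a component to find a non-separating cycle \cite{Tu}.

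Section~\ref{ends} covers a neighbourhood of one end, using a sequence of cycles that separate this end from the rest of the graph. Section~\ref{final} joins these covers. The difficulty there is that several disjoint cycles cannot in general be prescribed, as the two pentagons of a $2$-factor of the Petersen graph show. We therefore attach the neighbourhood of each end along a path, and design a flow for which the construction of \cite{OAI} is forced to run a cycle along each of these paths.

\section{Preliminaries}\label{prelim}

\subsection{Regions and ends}

Let $G$ be connected and locally finite. We write $\delta(X)$ for the set of edges between $X$ and $V(G)\setminus X$. A \textbf{region} is a connected vertex set $X$ with $\delta(X)$ finite. An end $\omega$ \textbf{lives in} $X$ if its rays have tails in $X$. The region is \textbf{boundary-linked} to $\omega$ if the edges of $\delta(X)$ are the first edges of edge-disjoint rays of $\omega$ that continue inside $X$. In a cubic graph, such rays are disjoint inside $X$.

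\begin{theorem}[{\cite[Theorems 1.1 and 3.2, Lemma 3.3]{PR}}]\label{treecut}
There are a locally finite rooted tree $T$ and a partition $(V_t)_{t\in T}$ of $V(G)$ into finite, possibly empty sets with the following properties. Each $C_t=\bigcup_{s\ge t}V_s$ is a region. The rays $t_0t_1\dots$ from the root correspond bijectively to the ends of $G$, the end of such a ray being the one that lives in every $C_{t_n}$. Its edge-degree is $\liminf_n|\delta(C_{t_n})|$.
\end{theorem}

\begin{lemma}[{\cite[Lemma 10]{BS}, \cite[Lemma 4.1 and Corollary 4.2]{PR}}]\label{menger}
Let $\omega$ be an end of $G$.
\begin{enumerate}
\item[(a)] For finite $S\ne\emptyset$, the maximum number of edge-disjoint rays of $\omega$ starting in $S$ equals the minimum number of edges separating $S$ from $\omega$.
\item[(b)] A region $X\neq V(G)$ in which $\omega$ lives is boundary-linked to $\omega$ if $|\delta(Y)|\ge|\delta(X)|$ for all regions $Y\subseteq X$ in which $\omega$ lives.
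\end{enumerate}
\end{lemma}

For a cycle $D$, a \textbf{$D$-piece} is a chord of $D$, or a component of $G-V(D)$ together with its edges to $D$.

\subsection{Labellings and flows}

A \textbf{labelling} gives each edge a set of two colours. It is \textbf{even} at a vertex if each colour occurs an even number of times there, and \textbf{finitary} if each colour occurs on only finitely many edges. A graph has a cycle double cover if and only if it has a finitary labelling that is even everywhere. A \textbf{cover relative to} a cycle $D$ is defined in the same way as such a labelling, except that each edge of $D$ gets just one colour. It exists if and only if some cycle double cover contains $D$.

Let $\F$ be the field with four elements. A label $\{a,b\}\subseteq\F$ is \textbf{plain}, and its \textbf{value} is $a+b\neq0$. There are two plain labels of each non-zero value, and they are complementary in $\F$. We add labels by symmetric difference. If the values of some plain labels sum to $0$, then the labels sum to $\emptyset$ or to $\F$, and complementing one of them switches between these outcomes.

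Define $q\colon\F\to\F_2$ by $q(a)=1$ for $a\ne0$ and $q(0)=0$. Then $\langle a,b\rangle=q(a+b)+q(a)+q(b)$ is a symmetric bilinear form over $\F_2$. It equals $1$ exactly when $a$ and $b$ are distinct and non-zero.

A \textbf{flow} assigns \emph{non-zero} values to the edges so that they sum to $0$ at each vertex. Unless stated otherwise, its values lie in $\F$. Every permutation of $\F\setminus\{0\}$ maps flows to flows.

The next lemma is the heart of the finite cycle double cover theorem. We recall its proof to confirm the form in which we use it.

\begin{lemma}[OpenAI \cite{OAI}]\label{lift}
Let $f$ be an $\F_2^3$-valued flow on a finite loopless cubic graph. Then there is a labelling with colours from $\F_2^3$, even everywhere, in which the two colours of each edge $e$ sum to $f(e)$.
\end{lemma}

\begin{proof}
For an edge $e$ at $v$, let $g_{v,e}$ be the value of another edge at $v$. It suffices to find vectors $t_v$ with $t_u+g_{u,e}+t_v+g_{v,e}\in\{0,f(e)\}$ for all $e=uv$, and to label $e$ by $t_v+g_{v,e}+\{0,f(e)\}$. By duality we must show that $\sum_v\sum_{e\ni v}\eta_e(g_{v,e})=0$ for all linear functionals $\eta_e$ with $\eta_e(f(e))=0$ and $\sum_{e\ni v}\eta_e=0$. At a vertex $v$, these conditions make $\eta_e(f(e'))$ the same bit $\lambda_v$ for all distinct $e,e'$ at $v$, and the inner sum is $\lambda_v$. If $\lambda_v=1$, all three functionals are non-zero. If $\lambda_v=0$, they vanish on a common plane and sum to zero, so an even number of them are non-zero. Hence $\sum_v\lambda_v$ counts each edge with $\eta_e\neq0$ twice.
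\end{proof}

\begin{lemma}[Ulyanov {\cite[Lemma 5.1]{Ul}}]\label{balance}
Let $U$ be finite. For distinct $u,v\in U$, let $\beta_{uv}\colon\F\times\F\to\F_2$ be $\F_2$-bilinear, with $\beta_{uv}(a,b)=\beta_{vu}(b,a)$. Then there are $t_u\in\F\setminus\{0\}$ such that $\sum_{v\ne u}\beta_{uv}(t_u,t_v)=0$ for every $u\in U$.
\end{lemma}

\section{Cycles that do not separate a matching}\label{matching}

This section supplies the cycles for the induction in Section~\ref{models}. A cycle \textbf{meets} an edge if it contains at least one of its endvertices.

\begin{lemma}\label{structure}
Let $\Gamma$ be a finite $3$-edge-connected cubic graph, $M$ a matching with at least two edges, and $b$ an edge. Then $\Gamma$ has a cycle $D$ satisfying one of the following.
\begin{enumerate}
\item[(I)] $b\notin E(D)$, and $D$ contains at most one edge of $M$ and meets at least two. The edge $b$ and all edges of $M\setminus E(D)$ lie in one component of $\Gamma-E(D)$.
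\item[(II)] $b\in E(D)$, and $D$ contains no edge of $M$ and meets at least one. All edges of $M$ lie in one component of $\Gamma-E(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a counterexample with fewest vertices. It has at least four vertices, so it is simple. Call a cut of three edges \emph{proper} if both sides have more than one vertex. We use the standard facts that proper $3$-cuts are matchings, have connected sides, and do not cross.

\begin{claim}\label{delete}
Every edge other than $b$ with no endvertex in $V(M)$ lies in a proper $3$-cut.
\end{claim}

Otherwise, deleting this edge and suppressing its endvertices gives a smaller $3$-edge-connected cubic graph. Apply the lemma to it, with $M$ and the edge containing $b$. The cycle obtained also works in $\Gamma$.

\medskip
Subdivide $b$ by a vertex $r$ to obtain $\Gamma^\circ$, and call the edges of $M\setminus\{b\}$ \emph{marked}. A triangle of $\Gamma-b$ is \emph{thin} if it contains a marked edge and its third vertex, the \emph{apex}, is not in $V(M)$. Two distinct edges at a vertex $v$ form an \emph{allowed pair} unless one of them is marked, or both lie in a thin triangle with apex $v$. Every unmarked edge at $v$ is in an allowed pair. Moreover, if a pair is allowed and the third edge at $v$ is unmarked, then that edge forms an allowed pair with one of the two.

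A \emph{route} is a walk along unmarked edges that uses an allowed pair at each inner vertex. A \emph{lasso} with \emph{top} $z$ is a cycle that is either a route from $z$ to $z$, or a route from $z$ closed up by a marked edge at $z$. A lasso contains at most one marked edge, and it is never a thin triangle.

\begin{claim}\label{lasso}
Let $u\in X\subseteq V(\Gamma^\circ)$, where $\Gamma^\circ[X]$ has minimum degree at least two. Suppose that at each vertex of $X-u$ that has degree two in $\Gamma^\circ[X]$, the two edges form an allowed pair. Then $X$ contains a lasso, and a path from $u$ to its top that is otherwise disjoint from it.
\end{claim}

Indeed, a route starting at $u$ can be continued in $X$ forever. Stop when it first repeats a vertex or has visited both endvertices of a marked edge.

\begin{claim}\label{core}
Let $D$ be a lasso with top $z$, let $R$ be a component of $\Gamma^\circ-V(D)$, and put $X=V(\Gamma^\circ)\setminus R$. Suppose that either $z=r$, or $r\in R$ and $z$ has a neighbour in $R$. Suppose also:
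\begin{enumerate}
\item[(i)] no lasso in $X-z$ has its top joined to $z$ by a path in $X$ otherwise disjoint from it;
\item[(ii)] every lasso in $X$ with top $z$ contains all neighbours of $R$.
\end{enumerate}
Then $X=V(D)$, and every vertex of $D-r$ has a neighbour in $R$.
\end{claim}

If there is a marked edge at $z$, regard it as unmarked for the proof of this claim, keeping the same thin triangles. Consider routes in $X$ that start at $z$ and do not have $z$ as an inner vertex. By (i), such a route neither repeats a vertex of $X-z$ nor contains both endvertices of a marked edge. It can be continued until it returns to $z$, because every vertex with a neighbour in $R$ lies on $D$. So it extends to a lasso with top $z$.

Let $H$ be the union of these lassos. Exactly two edges at $z$ lie in $X$. Orient all the lassos so that they leave $z$ by the same edge. No edge receives both directions: otherwise we could follow one lasso through this edge and return backwards along another, repeating the first vertex after $z$. At a vertex of $H-z$ there is only one incoming edge or only one outgoing edge, so each incoming edge forms an allowed pair with each outgoing edge. Thus directed walks from $z$ are routes until they return to $z$. Consequently $H-z$ has no directed cycle, and no directed path of $H-z$ contains both endvertices of a marked edge.

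Every unmarked edge of $\Gamma^\circ[X]$ at a vertex of $H$ lies in $H$, since a route can enter it from one of the two directions along a lasso. Hence only marked edges leave $X\setminus V(H)$. If this set were non-empty, Claim~\ref{lasso} would contradict (i). So $X=V(H)$.

Let $y_1,\dots,y_l$ be the neighbours of $R$ other than $z$, and put $y_0=y_{l+1}=z$. By (ii) and acyclicity we can number them so that all our lassos visit them in this order. Let $X_i$ be the set of vertices strictly between $y_i$ and $y_{i+1}$ on some lasso. The only edges of $H$ that can leave $X_i$ are the outgoing edge at $y_i$ and the incoming edge at $y_{i+1}$. No marked edge leaves $X_i$, as its endvertices would lie on a directed path of $H-z$. Since $X_i$ is a proper subset of $V(\Gamma)$, and $\Gamma$ is $3$-edge-connected, $X_i$ is empty. This proves the claim.

\medskip
For a lasso $D$ avoiding $r$, let $R(D)$ be the component of $\Gamma^\circ-V(D)$ containing $r$. Call $D$ \emph{anchored} if its top has a neighbour in $R(D)$.

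\medskip\noindent\textbf{Case 1: there is an anchored lasso.}
A \emph{shore} is either $V(\Gamma)$, or a side of a proper $3$-cut that does not contain both endvertices of $b$. Choose a minimal shore $W$ containing an anchored lasso, and in it an anchored lasso $D$ with $R(D)$ maximal. All vertices outside $W$ lie in $R(D)$. Maximality therefore gives (i) and (ii) of Claim~\ref{core}, so $\Gamma-E(D)$ is connected. As (I) fails, $D$ meets at most one edge of $M$. Let $uu'$ be this edge if there is one, and any edge of $M$ otherwise.

Call an edge \emph{loose} if it is in no proper $3$-cut. By Claim~\ref{delete}, every loose edge of $D$ is incident with $u$ or $u'$. If all edges of $D$ are loose, then $D$ is a thin triangle or a $4$-cycle with chord $uu'$. The first is impossible. In the second case at most two edges leave $V(D)$, so $\Gamma=K_4$ and $D$ meets two edges of $M$, a contradiction.

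Thus $D$ crosses a proper $3$-cut. In each of its sides choose a minimal set that is a side of a proper $3$-cut crossed by $D$, and call these sets $W_1$ and $W_2$. Since $3$-cuts do not cross, we can number them so that $W_1$ is a shore properly contained in $W$. The cycle $D$ has an edge inside each $W_i$, and this edge is loose by minimality. So $uu'$ joins $W_1$ to $W_2$, and $D$ meets no marked edge inside $W_1$.

Of the three vertices of $W_1$ with an outside neighbour, two are entered by $D$ along a cut edge. At each of these, the two edges inside $W_1$ form an allowed pair, since otherwise $D$ would meet a marked edge inside $W_1$. Claim~\ref{lasso}, started at the third vertex, gives an anchored lasso in $W_1$. This contradicts the choice of $W$.

\medskip\noindent\textbf{Case 2: there is no anchored lasso.}
Write $b=st$. By Claim~\ref{lasso} with $X=V(\Gamma)$ and $u=s$, the two edges of $\Gamma-b$ at $t$ do not form an allowed pair. So $t$ is incident with a marked edge or is the apex of a thin triangle. Hence $b\notin M$, and every cycle through $b$ meets $M$.

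A route from $r$, when continued, returns to $r$ before repeating any other vertex or visiting both endvertices of a marked edge. So there is a lasso with top $r$ that is not spanning. Among lassos $D$ with top $r$ and components $R$ of $\Gamma^\circ-V(D)$, choose a pair with $|R|$ maximum. Then Claim~\ref{core} applies, and $D$ satisfies (II), a contradiction.
\end{proof}

\section{Poles and their models}\label{models}

A \textbf{dangling edge} has only one endvertex. A \textbf{pole} is a finite connected cubic graph with dangling edges in which at least two edges, dangling ones included, leave each non-empty vertex set. Its \textbf{roots} are the vertices with a dangling edge. Every connected vertex set in a pole defines a pole, with the edges that leave it as dangling edges. So does every finite region of an infinite connected bridgeless cubic graph.

Let $r$ be a root of a pole $Q$. A \textbf{model} of $(Q,r)$ is a finite graph $N$, of arbitrary degrees, that has the same dangling edges as $Q$, contains $r$ with the same three incident edges, and satisfies:
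\begin{enumerate}
\item[(M1)] $N$ has a flow.
\item[(M2)] Let $x\colon E(N)\to\F\setminus\{0\}$ sum to zero at every vertex except possibly $r$. Give each dangling edge $e$ either of the plain labels of value $x(e)$. Then these labels extend to a labelling of $Q$ that is even at every vertex except possibly $r$, and in which each edge $e$ at $r$ has a plain label of value $x(e)$.
\end{enumerate}
The extension may use colours outside $\F$. Summing over all vertices shows:
\begin{enumerate}
\item[(E)] If the prescribed labels sum to $\emptyset$, then the extension is also even at $r$.
\end{enumerate}
When the choice of $r$ does not matter, we speak of a model of $Q$.

\begin{theorem}\label{model}
For every pole $Q$ and every root $r$, there is a model of $(Q,r)$.
\end{theorem}

We first record two ways of using models.

\begin{lemma}\label{glue}
Partition a pole $Q$ into connected sets $V_0,\dots,V_k$, with a root $r\in V_0$. Take a model of $(V_0,r)$ and models of the other parts, and join them along the edges between the parts. The resulting graph satisfies \textup{(M2)} for $(Q,r)$.
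\end{lemma}

\begin{proof}
Given $x$, put plain labels of the right values on the edges between the parts. For $i\ge1$, the labels on the edges leaving $V_i$ sum to $\emptyset$ or $\F$. Take a spanning tree on the parts, and work from its leaves towards $V_0$, complementing the labels of tree edges so that all these sums become $\emptyset$. Apply (E) to $V_1,\dots,V_k$, and (M2) to $V_0$.
\end{proof}

The next proof is Ulyanov's argument for dominating cycles \cite{Ul}, with models in place of his stars.

\begin{lemma}\label{circuit}
Let $D$ be a cycle in a finite subcubic graph $H$. If every $D$-piece is a chord or a pole with a model, then $H$ has a cover relative to $D$.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_n$ be the vertices of degree three on $D$, in cyclic order. For a piece $u$, let $I_u$ be the set of indices of its attachments. Fix a flow on each model and a non-zero value on each chord, and let $y_i$ be the value at the third edge of $v_i$. Then $\sum_{i\in I_u}y_i=0$. Therefore
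\[
\beta_{uv}(a,b)=\sum_{i\in I_u,\ j\in I_v,\ j<i}\langle ay_i,by_j\rangle
\]
satisfies the hypothesis of Lemma~\ref{balance}. Take the elements $t_u$ that it provides. Put $z_i=t_uy_i$ for $i\in I_u$, and $a_i=z_1+\dots+z_i$, so that $a_0=a_n=0$. Give the segment of $D$ from $v_i$ to $v_{i+1}$ the colour $a_i$, and the third edge at $v_i$ the label $\{a_{i-1},a_i\}$. Now
\[
\sum_{i\in I_u}\bigl(q(a_{i-1})+q(a_i)\bigr)=q\Bigl(\sum_{i\in I_u}z_i\Bigr)+\sum_{v\neq u}\beta_{uv}(t_u,t_v)=0.
\]
So the labels at the attachments of $u$ sum to $\emptyset$ rather than to $\F$. For a chord this says that its two labels agree. For a pole, apply (E) to its flow multiplied by $t_u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{model}]
Let $(Q,r)$ be a counterexample whose vertex set $V$ is smallest. In this proof, $\delta(X)$ denotes the set of edges between $X$ and $V\setminus X$, so it contains no dangling edge of $Q$.

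A single vertex is its own model. By Lemma~\ref{glue}, so is every pole that has a flow. Across a cut edge we can glue models of the two sides, after scaling one flow. Hence $|V|\ge3$ and $Q$ is $2$-edge-connected. In particular $Q$ has no cutvertex, and each root has just one dangling edge.

\begin{claim}\label{hasroot}
Every set $W$ with $|\delta(W)|=2$ contains a root.
\end{claim}

Otherwise replace $W$ and $\delta(W)$ by a single edge. By (E), the pole $W$ has an even labelling with equal labels on its two dangling edges, and its colours can be renamed at will. So a model of the smaller pole is a model of $Q$.

\medskip
A \emph{bead} is either $\{r\}$, or a set $Y\not\ni r$ with $|\delta(Y)|=2$ and $|V\setminus Y|\ge2$. The two edges of $\delta(Y)$ are its \emph{legs}. Both $Y$ and $V\setminus Y$ are connected, and each root forms a bead by itself.

\begin{claim}\label{elastic}
Every bead has a model in which any two distinct non-zero values on the legs extend to a flow.
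\end{claim}

This is clear for $\{r\}$. For another bead $Y$, take a model and a flow on it. If the legs have distinct values, we are done by permuting values. Suppose they are equal, and take a model $N'$ of $(V\setminus Y,r)$ with a flow. If this flow is also equal on the legs, Lemma~\ref{glue} gives a model of $Q$.

Otherwise, form $Y^+$ from $Y$ by joining its legs at a new root $r'$. By Claim~\ref{hasroot} this is a pole. It is smaller than $Q$, so $(Y^+,r')$ has a model $N^+$. Join $N^+-r'$ to $N'$ along the legs. A flow on $N^+$ has distinct values on the legs, so it can be matched with the flow on $N'$. For (M2), first apply (M2) for $N^+$. This labels $Y$ evenly, with plain labels of the right values on the legs. Then apply (M2) for $N'$. So again $Q$ has a model, a contradiction.

\begin{claim}\label{series}
No edge joins two disjoint beads.
\end{claim}

By definition, two disjoint beads cannot cover $V$. If they are adjacent, they therefore share exactly one leg, and the rest of $Q$ is connected. Take a flow on a model of the rest. Give the common leg a value different from those of the other two legs, and apply Claim~\ref{elastic} and Lemma~\ref{glue}.

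\medskip
A \emph{socket} of a connected set $P\subsetneq V$ is a bead contained in $P$ with a leg in $\delta(P)$. Write $x(S)$ for the sum of $x$ over an edge set $S$. Whenever $r\in P$, models of $P$ are taken with respect to $r$.

\begin{claim}\label{kempe}
If $P$ has a socket, then some model of $P$ has a flow $x$ with $x(\delta(P))\ne0$. If $P$ has two disjoint sockets, then some model of $P$ has a flow $x$ with $x(\delta(P))=0$.
\end{claim}

Let $Y$ be a socket. If $Y=P$, use Claim~\ref{elastic}. Otherwise one leg of $Y$ is a cut edge of $P$, and $P\setminus Y$ is connected. After a flow on a model of $P\setminus Y$ has been chosen, two values are available for the other leg, and one of them makes the sum non-zero.

Now let $Y_1,Y_2$ be disjoint sockets, with legs $e_i\in\delta(P)$ and $o_i\notin\delta(P)$. By Claim~\ref{series}, the set $P\setminus(Y_1\cup Y_2)$ is non-empty and connected. Take a flow $x$ on a model of it, and put $S=\delta(P)\setminus\{e_1,e_2\}$. By Claim~\ref{elastic} and Lemma~\ref{glue}, we need values $x(e_i)\notin\{0,x(o_i)\}$ with sum $x(S)$. If $x(o_1)\neq x(o_2)$, every sum is possible. If $x(o_1)=x(o_2)=\gamma$, the sums $0$ and $\gamma$ are possible.

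In the remaining case, $x(S)=\alpha\notin\{0,\gamma\}$. The edges with values in $\{\alpha,\gamma\}$ form an even subgraph of the model. So they split into closed trails and trails between dangling edges. An odd number of these edges lie in $S$, so some trail has exactly one end in $S$. Add $\alpha+\gamma$ along it. Then $x(S)$ becomes $\gamma$, and at most one $x(o_i)$ changes. We are now in one of the earlier cases.

\begin{claim}\label{fork}
No vertex outside two disjoint beads is adjacent to both.
\end{claim}

By Claim~\ref{series}, such a vertex $z$ is not a root. Apply the second part of Claim~\ref{kempe} to $V\setminus\{z\}$, and glue on $z$.

\begin{claim}\label{reducible}
Let $D$ be a cycle avoiding $r$, and $P$ the component of $Q-V(D)$ containing $r$. Then neither of the following holds.
\begin{enumerate}
\item[(a)] $P$ contains all roots and has two disjoint sockets.
\item[(b)] $P$ has a socket, and either the only root outside $P$ is a single vertex of $D$, or all roots outside $P$ lie in one further component $P'$ that has a socket.
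\end{enumerate}
\end{claim}

Suppose one of them holds. Take models of $P$ and $P'$ from Claim~\ref{kempe}, with sum zero in (a) and non-zero sums in (b). Attach the edges of $\delta(P)$ to a new vertex $d$. If $D$ contains a root, attach its dangling edge to $d$. If $P'$ is present, attach $\delta(P')$ to another new vertex $d'$, and add the edge $dd'$. After scaling the flow for $P'$, we see that the resulting graph satisfies (M1).

To check (M2), let $x$ and the dangling labels be given. Let $S$ consist of the edges from $D$ to $P$ and $P'$, and the dangling edge at $D$ if there is one. As $x(S)=0$, we can colour $E(D)$ from $\F$ so that the colour changes by $x(e)$ at each $e\in S$ and nowhere else. Label each $e\in S$ by the two colours next to it.

Adding a constant $\tau$ to all colours on $D$ complements the label of $e\in S$ exactly if $\langle\tau,x(e)\rangle=1$. In case (b) we have $x(S\setminus\delta(P))\neq0$. So we can choose $\tau$ such that the dangling edge at $D$ gets its prescribed label, or such that the labels on all edges leaving $P'$ sum to $\emptyset$. Extend over $P'$ by (E), and over $P$ by (M2).

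Finally, apply Lemma~\ref{circuit} to $D$ and its remaining pieces, using new colours. This labels these pieces and supplies a second colour for each edge of $D$. So $Q$ has a model, and the claim follows.

\medskip
Call a bead $Y\ne\{r\}$ \emph{passable} if it contains a path between its legs with the following property. Either $Y$ has just one root and it lies on the path, or all roots of $Y$ lie in one component of $Y$ minus the path, and this component has a socket. A root other than $r$ is a passable bead.

Choose a family of disjoint beads that covers all roots and consists of $\{r\}$ and passable beads. Subject to this, let it cover as many vertices as possible. Replace each of its beads, together with the legs, by one edge. By Claims~\ref{series} and~\ref{fork}, we obtain a $2$-edge-connected cubic graph $\Gamma$ in which the new edges form a matching $M$. As a pole has at least two dangling edges, $|M|\ge2$. Let $b_r\in M$ be the edge representing $r$.

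Suppose first that $\Gamma$ is $3$-edge-connected. Lemma~\ref{structure} with $b=b_r$ gives a cycle as in (I). If it contains an edge of $M$, lead it through the corresponding passable bead. Every other edge of $M$ that it meets gives a socket of the component containing $r$. This contradicts Claim~\ref{reducible}.

Otherwise, choose a minimal side $W$ of a $2$-edge cut of $\Gamma$ that does not contain both endvertices of $b_r$. Let $Y$ consist of $W$ and the beads represented by edges inside $W$. Then $Y$ is a bead. Join the two vertices of degree two in $\Gamma[W]$ by a new edge $b$. The resulting graph is $3$-edge-connected by minimality, and by Claim~\ref{hasroot} it contains an edge of $M$.

If it contains exactly one, a cycle through this edge and $b$ shows that $Y$ is passable. If it contains more, apply Lemma~\ref{structure}. Outcome (I) contradicts Claim~\ref{reducible} as before, with $b$ representing the connected set $V\setminus Y$. Outcome (II) shows that $Y$ is passable. So $Y$ is passable in any case, and this contradicts the choice of our family.
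\end{proof}

After suppressing the vertices of degree two outside the given cycle, we obtain from Theorem~\ref{model} and Lemma~\ref{circuit}:

\begin{corollary}\label{strong}
A finite, connected, bridgeless, subcubic graph has a cover relative to each of its cycles.\qed
\end{corollary}

\section{Covering the neighbourhood of an end}\label{ends}

Throughout this section, $G$ is a $3$-edge-connected cubic graph with finitely many ends, and $\omega$ is one of them. For a finite subgraph $C$, let $O(C)$ be the component of $G-V(C)$ in which $\omega$ lives. We say that $C$ \textbf{cuts off} $\omega$ from a set $S$ if $O(C)$ avoids $S$ and no other end lives in $O(C)$. A \textbf{gate} of a cycle $C$ is an edge of $C$ whose endvertices start two disjoint rays of $\omega$ that otherwise avoid $C$.

Let $R$ be a double ray with both tails in $\omega$, and let $S$ be a finite set meeting $R$. To \textbf{reroute $R$ outside $S$} means to keep a finite subpath containing $V(R)\cap S$, and to extend it to a double ray by two rays of $\omega$ that avoid $S$.

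\subsection{Separating cycles}

\begin{lemma}\label{wall}
We can reroute $R$ outside $S$ so that a finite subpath of it cuts off $\omega$ from $S$.
\end{lemma}

\begin{proof}
Enlarge $S$ so that no other end lives in $K=O(S)$. Let $I\subseteq K-R$ be finite and contain all neighbours of $S$ in $K-R$. Choose the rerouting, again called $R$, and the set $I$ so that the number $j$ of edges from $I$ to $K-R-I$ is minimum. If $j=0$, any subpath containing all vertices of $R$ in or adjacent to $S\cup I$ will do. Suppose that $j>0$.

Assume that a neighbour $w$ of $I$ lies on a double ray $L$ in $K-R-I$. Both tails of $L$ are in $\omega$, so there are $R$--$L$ paths arbitrarily far out. Replace a tail of $R$ by such a path, followed by the ray of $L$ that passes through $w$. We can do this so that the discarded tail has no neighbour in $S\cup I$. Then $j$ decreases, a contradiction.

By Menger's theorem and K\H{o}nig's lemma, each neighbour $w$ of $I$ in $K-R-I$ therefore lies in a finite set that is left by at most one edge of $K-R-I$. Adding these sets to $I$ gives a larger set that also attains $j$. Repeating this yields $I=I_0\subsetneq I_1\subsetneq\dots$, whose union contains an infinite component of $K-R$. We may assume that each $I_n$ meets only the finitely many components of $K-R$ that meet $I_0$.

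An infinite component of $K-R$ sends infinitely many edges to $R$, as only one end lives in $K$. So for large $n$, on one of the two tails of $R$, the last vertex $y$ with a neighbour in $I_n$ lies beyond $S$ and its neighbours, and its neighbour in $I_n$ belongs to an infinite component of $K-R$. Replace the tail after $y$ by a ray of that component starting at this neighbour, and delete this ray from $I_n$. The ray uses one of the $j$ edges, and the discarded tail has no neighbour in $I_n$. So $j$ decreases, a contradiction.
\end{proof}

\begin{lemma}\label{gate}
We can reroute $R$ outside $S$ so that a finite subpath containing $V(R)\cap S$, together with one further edge, forms a cycle that cuts off $\omega$ from $S$. This further edge is a gate of the cycle.
\end{lemma}

\begin{proof}
Take a path $P\supseteq V(R)\cap S$ from Lemma~\ref{wall}. The two remaining tails lie in $O=O(P)$. Let $B\subseteq O$ be a finite connected set containing all vertices of $O$ with a neighbour outside $O$. Consider disjoint rays $R_1,R_2$ in $O$ with the same first vertices as these tails, and an $R_1$--$R_2$ path $L$ in $O-B$. Choose them with $L$ shortest. It suffices to show that $L$ is a single edge.

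If not, let $W$ be the component of $O-R_1-R_2$ containing the interior of $L$. Suppose that $W$ has an edge to one of the rays, say $R_1$, that is not in $L$. Then there is a path from an inner vertex $w$ of $L$ to $R_1$ that is otherwise disjoint from $L$ and the rays. Divert $R_1$ along this path and the part of $L$ between $w$ and $R_1$. The rest of $L$ is then a shorter choice, a contradiction.

So the two end edges of $L$ are the only edges from $W$ to the rays. Since $B$ is connected, meets the rays and avoids $L$, it avoids $W$. Hence $|\delta(W)|=2$, a contradiction.
\end{proof}

\begin{lemma}\label{tube}
Let $C$ be a cycle with a gate such that $\omega$ is the only end living in $O(C)$. Let $H$ be the union of $C$, the $C$-piece containing $O(C)$, and any set of finite $C$-pieces. Then $H$ has a cover relative to $C$.
\end{lemma}

\begin{proof}
Put $C_0=C$. Given $C_n$ with a gate $g_n$, apply Lemma~\ref{gate} to the double ray formed by $g_n$ and its two rays, where $S$ consists of $V(C_n)$ and its neighbours. We get a cycle $C_{n+1}$ with a gate. It meets $C_n$ exactly in $g_n$, and otherwise lies in $O(C_n)$. The sets $O(C_n)$ decrease, have finite successive differences, and have empty intersection.

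The symmetric difference $D_n=C_n\triangle C_{n+1}$ is a cycle. Let $H_n$ consist of $D_n$ and all edges incident with $O(C_n)$ but not with $O(C_{n+1})$. Add the given finite $C$-pieces to $H_0$. Each vertex of $H_n-V(D_n)$ has all its edges in $H_n$, so $H_n$ is a finite connected bridgeless graph. By Corollary~\ref{strong} it has a cover relative to $D_n$. Choose these covers with disjoint sets of colours.

An edge of $C$ lies in exactly one $D_n$. Any other edge of $\bigcup_nC_n$ lies in exactly two of the $D_n$, and in no further $H_n$. Every remaining edge of $H$ lies in exactly one $H_n$. So the union of the covers is a cover of $H$ relative to $C$.
\end{proof}

\subsection{Sealing an end}

A cycle $D$ \textbf{seals} $\omega$ if it has a gate, $\omega$ is the only end living in $O(D)$, and there are a path $P\subseteq D$ and a finite component $Z$ of $G-V(D)$ with the following properties:
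\begin{itemize}
\item every $D$-piece other than that of $Z$ which attaches to an inner vertex of $P$ attaches only to inner vertices of $P$;
\item the piece containing $O(D)$ is one of these.
\end{itemize}
We call these pieces \textbf{sealed}. After they are deleted, every remaining edge off $P$ at an inner vertex of $P$ goes to $Z$.

\begin{lemma}\label{seal}
Let $Q\neq V(G)$ be a region in which $\omega$ lives, with $G[Q]$ $2$-edge-connected. Then $Q$ contains a cycle $D$ that seals $\omega$ and is incident with at least two edges of $\delta(Q)$, and for which $Z$ and the sealed pieces lie in $Q$.
\end{lemma}

\begin{proof}
By Lemma~\ref{menger}(a), there are three disjoint rays of $\omega$ in $Q$ whose first vertices $a_1,a_2,a_3$ are incident with $\delta(Q)$. For $i=2,3$, take a cycle $C_i$ in $Q$ through $a_1$ and $a_i$. Suppose that each $C_i$ lies in a set $W_i\subseteq Q$ in which $\omega$ does not live, and which is left by at most two edges of $G[Q]$. At least two edges of $G[Q]$ leave $W_2\cap W_3$. By submodularity, at most two leave $W_2\cup W_3$, which contradicts the existence of the three rays.

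So for one of these cycles, say $C_2$, there are three disjoint rays of $\omega$ in $Q$ that start on it and otherwise avoid it. Two of them start on the same arc between $a_1$ and $a_2$. This gives a double ray in $Q$ through $a_1$ and $a_2$, with both tails in $\omega$. By Lemma~\ref{wall}, we can choose such a double ray $R$ with a finite subpath $P_0$ through $a_1,a_2$ that cuts off $\omega$ from the endvertices of $\delta(Q)$.

By Lemma~\ref{menger}(b), $O(P_0)$ contains a region $K_0$ that is boundary-linked to $\omega$. Then $G[K_0]$ is $2$-edge-connected. Indeed, a cut edge would have a finite side, this side could be incident with at most one edge of $\delta(K_0)$, and so at most two edges of $G$ would leave it.

Choose a finite $2$-edge-connected subgraph $B$ of $G[K_0]$ that contains all vertices of $K_0$ incident with $\delta(K_0)$. Let $K\subseteq K_0-B$ be a region in which $\omega$ lives, with $k=|\delta(K)|\ge3$ minimum. It is boundary-linked to $\omega$. The finite set $A=K_0\setminus K$ induces a $2$-edge-connected graph: a connected set in $A-B$ with at most one edge to the rest of $A$ would have at least two edges to $K$, and adding it to $K$ would decrease $k$. In particular, the edges of $\delta(K)$ have distinct endvertices in $A$.

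Let $L_1,\dots,L_k$ be the disjoint rays in $K$ given by boundary-linkedness. Call two of them adjacent if a path in $K$ joins them and avoids the others. This defines a connected graph. By removing two leaves in succession from a spanning tree, we may assume that it remains connected without $L_1$ and $L_2$. So there is a finite connected set $Z_0\subseteq K-L_1-L_2$ that contains the first vertices of $L_3,\dots,L_k$.

Follow the two tails of $R$ from $P_0$ until they first meet $K_0$. Continue them by disjoint paths in the $2$-connected graph $G[A]$, and then along $L_1$ and $L_2$. Apply Lemma~\ref{gate} to this double ray, with $S$ consisting of $A$, $Z_0$ and the vertices of the double ray outside $K$. Let $D$ be the resulting cycle. It contains $P_0$ and exactly two edges of $\delta(K)$. Let $P$ consist of these two edges and the part of $D$ in $K$.

The component $Z$ of $G-V(D)$ containing $Z_0$ lies in $O(P_0)$ and differs from $O(D)$, so it is finite. All edges of $\delta(K)\setminus E(D)$ are incident with $Z$. Hence every other $D$-piece with an attachment in $K$ lies entirely in $K$. Since also $O(D)\subseteq K$, the cycle $D$ seals $\omega$.
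\end{proof}

\section{Proof of the main result}\label{final}

\subsection{Joining finitely many ends}

\begin{theorem}\label{cubic}
Every infinite $3$-edge-connected cubic graph $G$ with finitely many ends has a cycle double cover.
\end{theorem}

\begin{proof}
A \emph{plan} for a region $Q$ consists of a partition of $Q$ into finitely many parts, and non-zero values $x(e)\in\F$ on the edges leaving the parts, such that:
\begin{itemize}
\item each part is either a finite region, or the vertex set of a cycle that seals an end together with its sealed pieces;
\item for each such cycle, its component $Z$ is one of the finite parts;
\item for each part, the values on the edges leaving it sum to zero, and for a finite part they extend to a flow on a model of that part.
\end{itemize}

We show that every region $Q\ne V(G)$ has a plan, by induction on the number of ends living in it. If $Q$ is finite, take it as the only part and use Theorem~\ref{model}. So let $Q$ be infinite.

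Both sides of a cut edge of $G[Q]$ are incident with $\delta(Q)$. Hence there are only finitely many cut edges. Plans for the components left after deleting them can be combined by scaling their values, since these components are arranged in a tree. We may thus assume that $G[Q]$ is $2$-edge-connected.

Take a cycle $D$ from Lemma~\ref{seal}, and make it a part together with its sealed pieces. Fewer ends live in each remaining component of $G[Q]-V(D)$. So these components have plans, and $Z$ is a single part. At least two edges of $\delta(Q)$ are incident with $D$, and they have no values yet. Every element of $\F$ is a sum of two non-zero elements, so we can choose their values to make the sum around the new part zero. This completes the induction.

Apply this to $G-v$ for some vertex $v$. The three values at $v$ sum to zero, so adding the part $\{v\}$ gives a plan for $V(G)$.

\medskip
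Next we build a finite cubic graph. For any list of at least two non-zero elements of $\F$ with sum zero, there is a connected loopless cubic graph with a flow that has these values on its dangling edges. For two values take a pair of parallel edges, and for three take a vertex. In a longer list, join two different values at a vertex and use induction. If all values equal $\alpha$, first attach two of them to the endvertices of a new edge, which replaces them by two copies of another value.

Replace each finite part by such a \emph{substitute}. Delete the sealed pieces and suppress the vertices of degree two. Give arbitrary non-zero values to the remaining chords of the sealing cycles. We obtain a finite loopless cubic graph $H$ with non-zero values $x$ on all edges outside these cycles. Since the values around each cycle sum to zero, $x$ extends over the cycles, with zero values allowed, so as to sum to zero at every vertex. Define $f\colon E(H)\to\F\times\F_2$ by $f(e)=(x(e),1)$ on the cycles and $f(e)=(x(e),0)$ elsewhere. This is a flow. Take the labelling given by Lemma~\ref{lift}, and undo the suppression of vertices.

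Divide the eight colours into the two \emph{palettes} $\F\times\{0\}$ and $\F\times\{1\}$. An edge of a sealing cycle has one colour from each palette. Every other edge has both colours from the same palette. Adjacent edges share a colour and substitutes are connected, so all edges at a given substitute use the same palette. If we identify this palette with $\F$, the labels on the edges leaving the substitute are plain, have the values $x(e)$, and sum to $\emptyset$. By (E), they extend to an even labelling of the original finite part, where we take all additional colours to be new.

It remains to restore the sealed pieces. Let $D$ be a sealing cycle, with its path $P$ and component $Z$. At the inner vertices of $P$, all edges present so far other than those of $P$ go to $Z$. So one colour $c$, from the palette not used by $Z$, appears on every edge of $P$. By Lemma~\ref{tube}, the union of $D$ and its sealed pieces has a cover relative to $D$. Choose it with new colours. No sealed piece attaches outside the interior of $P$, so the first and last edges of $P$ have the same colour in this cover. Rename that colour $c$. Now use this cover on the sealed pieces, and on $P$ in place of the old colour $c$.

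Doing this for each of the finitely many sealing cycles gives a finitary labelling of $G$ that is even everywhere.
\end{proof}

\begin{corollary}\label{subcubic}
Let $G$ be connected, bridgeless and subcubic, with finitely many ends, all of edge-degree at least three. Then $G$ has a cycle double cover.
\end{corollary}

\begin{proof}
We use induction on the number of ends. If there are none, apply Corollary~\ref{strong}. If some $2$-edge cut has two infinite sides, contract each side in turn. The two labellings given by induction can be joined after renaming colours.

Otherwise consider the finite sets $W$ with $|\delta(W)|=2$. They are connected, and by submodularity the union of two that meet or are adjacent is again such a set. There is no infinite ascending chain of them. Indeed, its union would be an infinite region, and would contain three edge-disjoint rays starting in a single member of the chain. So every such set lies in a maximal one, and the maximal ones are disjoint and non-adjacent.

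Replace each maximal $W$, together with $\delta(W)$, by one edge. The result is cubic and $3$-edge-connected, so Theorem~\ref{cubic} applies. Extend the labelling over each $W$, using a cycle double cover of the finite graph in which $V(G)\setminus W$ is contracted. Each colour enters only finitely many of the sets $W$, so the labelling remains finitary.
\end{proof}

\subsection{Adding the ends of small edge-degree}

\begin{proof}[Proof of Theorem~\ref{main}]
Cover the loops separately, and replace each vertex of degree $d\ge4$ by a cycle of length $d$. This preserves bridgelessness and the ends, and does not increase their edge-degrees. A cycle double cover of the new graph yields one of the old. So we may assume that $G$ is subcubic.

Take the decomposition of Theorem~\ref{treecut}. Call a node $t$ other than the root \emph{small} if $|\delta(C_t)|\le3$ and no end of edge-degree at least four lives in $C_t$. As there are only finitely many such ends, the ray of every other end contains infinitely many small nodes.

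\begin{claim}\label{small}
Let $t$ be small. Any labels on $\delta(C_t)$ that sum to $\emptyset$ extend to a finitary labelling of the edges incident with $C_t$ that is even on $C_t$.
\end{claim}

The given labels use two or three colours, each on exactly two edges. We keep all colours in a linear order, always putting new colours last. Let $c$ be the first colour on $\delta(C_t)$, and join its two edges by a path $P$ in $C_t$. Consider the minimal small nodes $s>t$ for which $C_s$ avoids $P$. By K\H{o}nig's lemma there are finitely many of them, and their regions cover all but finitely many vertices of $C_t$.

Contract each of these regions, and identify all vertices outside $C_t$ to a vertex $v$. This gives a finite bridgeless subcubic graph. By Corollary~\ref{strong}, it has a cycle double cover containing the cycle formed by $P$ and $v$. Give this cycle the colour $c$. Colour the other cycles through $v$ in accordance with the labels on $\delta(C_t)$, and give new colours to all remaining cycles. Each $\delta(C_s)$ now has labels that sum to $\emptyset$ and avoid $c$. Repeat the construction in each $C_s$.

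Every edge is labelled at some stage. Each boundary carries at most three colours, and the first of them does not reach the next boundaries. So no colour survives more than three further stages after its introduction. Each stage labels finitely many edges, and the claim follows.

\medskip
Now contract $C_t$ for every minimal small node $t$. The resulting graph is connected, bridgeless and subcubic. Its ends correspond to the finitely many rooted rays of $T$ without small nodes. They have edge-degree at least four by Lemma~\ref{menger}(a), because its cuts are cuts of $G$. By Corollary~\ref{subcubic}, it has a finitary labelling that is even everywhere. Extend this over the contracted regions by Claim~\ref{small}, with disjoint sets of new colours. Each old colour enters only finitely many regions, so the resulting labelling of $G$ is finitary.
\end{proof}

\begin{remark}\label{limit}
The hypothesis on the ends is used to make the graphs $H_n$ in Lemma~\ref{tube} and the component $Z$ in Lemma~\ref{seal} finite. If ends of edge-degree at least four accumulate, these graphs may be infinite for every choice of the separating cycles. A natural next step would be a version of Theorem~\ref{model} for infinite regions in which the labellings are finitary. We do not know whether this holds, nor whether every infinite bridgeless graph has a cycle double cover.
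\end{remark}

\end{document}
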